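# Overtwisted bLobs and tight plastikstufes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Murphy, Niederkrüger, Plamenevskaya and Stipsicz proved that a Legendrian is loose if it avoids a small plastikstufe with spherical core and trivial rotation. They asked whether this holds for all plastikstufes and all bordered Legendrian open books (bLobs). We extend their theorem, in every dimension at least 5, to bLobs with arbitrary binding and monodromy whose page is formally a piece of the Legendrian unknot. We then show that the unrestricted statement is false: there are tight plastikstufes in every dimension at least 7, and from dimension 9 on they occur in closed weakly fillable manifolds.

## 1. Introduction

Contact structures are cooriented, and $\lambda=p\,dq$ on cotangent bundles. *Overtwisted* is meant in the sense of [BEM], and *tight* means not overtwisted.

Let $\alpha_{ot}=\cos r\,dz+r\sin r\,d\theta$ on $\mathbb R^3$, and let $D=\{z=0,\ r\le\pi\}$. A *plastikstufe* with closed core $Q$ is a copy of $D\times Q\subset(\mathbb R^3\times T^*Q,\ \alpha_{ot}+\lambda)$ together with a neighbourhood [Ni1]. It is *small* if it lies in a smooth ball.

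A *bLob* [MNW] in $(M^{2n+1},\ker\alpha)$ is a compact connected submanifold $N^{n+1}$ with nonempty boundary, carrying an open book $\theta:N\setminus B\to\mathbb R/2\pi\mathbb Z$. The binding $B\subset\operatorname{int}N$ is nonempty, and $\theta|_{\partial N}$ is a fibration. One requires $\alpha|_N=f\,d\theta$, with $f=0$ on $\partial N$ and $f>0$ elsewhere on $N\setminus B$. The *pages* $P_\theta$, the closures of the fibres, are compact connected Legendrians. Plastikstufes with connected core are bLobs.

### Previous results

- [MNPS, Theorem 1.1]: a Legendrian disjoint from a small plastikstufe with spherical core and trivial rotation is loose. Question 6.2 there asks whether the same holds for all plastikstufes and all bLobs.
- Casals, Murphy and Presas [CMP] proved that such a plastikstufe implies overtwistedness.
- Huang [Hu] states that every plastikstufe implies overtwistedness. He states the same for bLobs in dimension 5, and for bLobs whose page is a closed manifold times a surface. He leaves other bLobs open.
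- Chiang and Niederkrüger-Eid [CN] note that several points of Huang's proof are unclear to them. They give an independent proof for toric cores, extending [Ad].

### New results

Call the page $P$ of a bLob **trivial** if there is a smooth embedding $P\subset S^n$ such that $P\to M$ is formally homotopic, as a Legendrian immersion, to the restriction of the standard unknot $S^n\to M$.

**Theorem A.** *Let $M$ be a connected contact manifold of dimension $2n+1\ge5$ containing a bLob $N$ with trivial page. Then $M$ is overtwisted, and every closed connected Legendrian disjoint from $N$ is loose.*

The plastikstufes of [MNPS] have trivial page $S^{n-1}\times[0,1]$, so Theorem A contains their theorem. It needs no product structure, no condition on the monodromy, and no smallness of $N$. For example, when $n$ is odd it covers every small bLob whose page is a sphere with any number of holes, since $\pi_{n-1}U(n)=0$.

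**Theorem B.**

(a) *For every $n\ge4$ there is a closed, weakly fillable, tight contact manifold of dimension $2n+1$ containing a plastikstufe with core $S^2\times T^{n-3}$.*

(b) *The plastikstufe with core $S^2$ has a tight neighbourhood in the 7-manifold $\mathbb R^3\times T^*S^2$.*

*In both cases a standard unknot disjoint from the plastikstufe is not loose.*

This answers Question 6.2 of [MNPS] negatively. It also shows that the exactness hypothesis in the non-fillability theorem of [MNW], quoted as (T3) below, cannot be dropped.

**Theorem B contradicts [Hu, Theorem 1.2] in every dimension at least 7.** No result of [Hu] is used here. Theorem B is consistent with [CMP], [CN] and [MNW].

Dimension 7 is optimal, because in dimension 5 the core is a circle and [CN] applies. In dimension 7, Theorem A applies to every plastikstufe whose core is a null-homotopic $S^2$, and Theorem B(b) shows that "null-homotopic" cannot be omitted. We do not obtain a closed example in dimension 7, and we do not decide whether every small bLob implies overtwistedness.

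Theorem A is proved in §3. For Theorem B we construct a weakly fillable 5-manifold $\Sigma$ (§4) whose symplectization contains an exact Lagrangian $S^1\times S^2$ (§5). This gives a plastikstufe in $\Sigma\times\mathbb C^{n-2}$ (§6), and compact subsets of that manifold embed in closed weakly fillable ones (§7).

## 2. Tools

Besides Gromov's $h$-principles for Legendrian and Lagrangian immersions [EMi], we use the following results.

**(T1) Loose charts** ([Mu1]; [MNPS, §4]). Put $\phi(x)=\frac52x^{3/2}-\frac32x^{5/2}$. A connected Legendrian of dimension $n\ge2$ is loose if it has a chart of either of the following kinds.

1. The chart is $U\times\{|q|<2,|p|<2\}\subset J^1\mathbb R\times T^*\mathbb R^{n-1}$ with $U$ convex. The Legendrian is the zero section times the arc with front $\pm\phi(x)$, $0\le x<\frac53+\eta$, for some $\eta>0$.
2. The chart is a Darboux 3-ball times a neighbourhood of the zero section in $T^*S^{n-1}$. The Legendrian is a stabilized arc times the zero section.

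**(T2)** [CMP, Theorem 1.1]. In dimension at least 5 the following are equivalent: the manifold is overtwisted; the standard unknot is loose; there is a small plastikstufe with spherical core and trivial rotation.

A *weak filling* of a closed $(V^{2m+1},\alpha)$ is a compact symplectic $(W,\omega)$ with oriented boundary $V$ such that $\alpha\wedge(\omega+\tau\,d\alpha)^m>0$ on $V$ for all $\tau\ge0$.

**(T3)** [MNW, Theorem 4.4]. A closed contact manifold containing a bLob $N$ has no semipositive weak filling with $\omega|_N$ exact.

Semipositivity holds if $c_1$ vanishes on $\pi_2$. By (T2) and (T3), a closed manifold with a semipositive weak filling is tight.

**(T4) Lagrangian caps** [EM, Theorem 2.3, in dimension 6]. Let $X^6$ be a simply connected Liouville manifold with a negative end. Let $f$ be a proper exact Lagrangian immersion of a connected manifold, cylindrical at $-\infty$ over a loose Legendrian, with a finite even number of transverse double points. Suppose the complement of its image has infinite Gromov width. Then a compactly supported Hamiltonian regular homotopy makes $f$ an embedding.

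**(T5)** [Bo]. For every closed contact manifold $(V,\alpha)$ there is a contact form on $V\times T^2$ restricting to $\alpha$ on every $V\times\{pt\}$.

We also use an elementary device, called **area correction**. Suppose a plane curve ends in a radial ray. Then $\int r^2d\theta$ can be changed by any prescribed amount by adding a bump far out along the ray, inside an arbitrarily thin sector. This works smoothly in compact families. The same holds for $\int s\,d\theta$ and vertical rays in the $(\theta,s)$-plane.

## 3. Proof of Theorem A

Let $Q$ be a compact domain in a Legendrian $K$, and let $u$ be positive on $\operatorname{int}Q$ and vanish transversely on $\partial Q$. A *saucer* over $Q$ is a Legendrian with front $h\pm u^{3/2}$, where $h$ is smooth, lying in a fibrewise convex neighbourhood of $K$ in $J^1K$. A saucer over a ball is a standard unknot.

We take a thin saucer over $P_0$ and rotate its two sheets in opposite directions until they approach $P_\pi$, where a loose chart appears. Three-dimensional isotopies of this kind are used in [Hu].

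The singular foliation determines the contact germ along $N$ [Ni2, Theorem I.1.3]. So we have the following models.

- Near $B$, the ambient manifold is $(\mathbb R^3\times T^*B,\ dz+\frac12r^2d\theta+\lambda)$ and $N=\{z=0,\ p=0\}$. Write $x+iy=re^{i\theta}$. With $\zeta=z+xy/2$, the form on $\mathbb R^3$ is $d\zeta-y\,dx$.
- Near $\partial N$, it is $(\mathbb R\times T^*\partial N,\ dz+\lambda)$ and $N=\{z=0,\ p=s\,d\theta,\ s\ge0\}$. A Legendrian curve for $dz+s\,d\theta$ pulls back under $\theta|_{\partial N}$ to a Legendrian submanifold. With $\zeta=z+s\theta$, this form is $d\zeta-\theta\,ds$.

### Step 1. A Legendrian sphere containing the page

Extend $P=P_0$ by collars to a Legendrian $P^+$. Beyond $\partial N$, use $\{\theta=0,\ z=0,\ s\le0\}$. Beyond $B$, use $I\times B$, where $I\subset\mathbb R^3$ is a short Legendrian arc. It starts at the origin, follows a segment $I_0$ of the negative $x$-axis, and then leaves the plane $z=0$ for good. Thus $\partial P^+\cap N=\emptyset$.

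By triviality and homotopy extension, $P^+\to M$ extends to a formal Legendrian immersion of $S^n$. Generically $S^n\setminus P^+$ meets $N$ in finitely many points. Remove them by finger moves along arcs in $N$ running to $\partial N$. The relative $C^0$-dense $h$-principle and general position then give an embedded Legendrian sphere $K\supset P^+$ with
$$K\cap N=P\cup(I_0\times B).$$

Choose a small closed ball $\beta\subset B$ with centre $b$. Let $E$ be the closure of $K\setminus(P\cup(I\times\beta))$. Then $P\cup E$ is an $n$-ball with corners. Choose an embedded arc $\gamma\subset P_\pi$, disjoint from $E$, which starts along $I_0\times\{b\}$ and ends on $\partial N$ along an $s$-line.

Around $\gamma$ choose a Darboux box
$$\mathcal B=\{-\eta<x_1<\tfrac53+\eta,\ |x'|<\eta,\ |(y_1,y')|<\eta,\ |\zeta|<\eta\}\subset J^1\mathbb R^n,\qquad \eta<1,$$
in which $P_\pi$ is the part $0\le x_1\le\frac53$ of the zero section. By the relative Legendrian neighbourhood theorem, we may assume that near the ends of $\gamma$ the coordinates come from the models:

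- near $B$, we have $x_1=-x$ and $\zeta=z+xy/2$, and $x'$ are coordinates on a smaller ball in $\beta$;
- near $\partial N$, we have $x_1=\frac53-s$ and $\zeta=z+s(\theta-\pi)$.

Take $\overline{\mathcal B}$ disjoint from $E$. Also fix a neighbourhood of $K$ in $J^1K$ compatible with the models near $\partial P$.

### Step 2. Rotating the sheets

Fix functions $m,\tilde m$ on $[0,\infty)$ with positive derivative on $(0,\infty)$. Both equal $t^{3/2}$ near $t=0$, and $m(t)=t^2/2$, $\tilde m(t)=t$ for $t\ge1$. For small $\varepsilon>0$, let $c_\varepsilon$ and $d_\varepsilon$ be the Legendrian curves in the two models with fronts
$$\zeta=\pm(\tan\varepsilon)\,m(x),\qquad \zeta=\pm\varepsilon\,\tilde m(s).$$
Outside compact sets they are the rays $\{\theta=\pm\varepsilon,\ z=0\}$.

Extend them to families $c_\tau,d_\tau$, for $\varepsilon\le\tau\le\pi-\varepsilon$, with the following properties.

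1. Their projections to the $(x,y)$-plane and to the strip $\{(\theta,s):|\theta|<\pi\}$ are embedded. They are symmetric about the axes $y=0$ and $\theta=0$ respectively, and meet these axes only at the origin.
2. They are independent of $\tau$ near the origin, and equal $\{\theta=\pm\tau,\ z=0\}$ outside a compact set.
3. In $\{|\theta|\ge\pi-1,\ s\ge-1\}$, the curve $d_{\pi-\varepsilon}$ consists exactly of the two lines $\{\theta=\pm(\pi-\varepsilon),\ z=0\}$.

To construct them, isotope one half of each plane curve within its half-plane or half-strip, and reflect. Area correction ensures that the lift returns to $z=0$.

Let $c'$ be the curve with front $\zeta=\pm(\tan\varepsilon)\,m(-x)$. It has the same ends as $c_{\pi-\varepsilon}$, and its plane projection is embedded. By a plane isotopy and area correction, a compactly supported contact isotopy of $\mathbb R^3$ takes $c_{\pi-\varepsilon}$ to $c'$.

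Now rescale all these curves and isotopies by
$$(x,y,z)\mapsto(\delta x,\delta y,\delta^2z),\qquad(\theta,s,z)\mapsto(\theta,\delta s,\delta z),$$
where $\delta$ is small and is chosen after $\varepsilon$. Let $\Lambda_\tau$ be the closed Legendrian obtained from $P_\tau\cup P_{-\tau}$ by using $c_\tau\times B$ near $B$ and the pullback of $d_\tau$ near $\partial N$. Define $\Lambda'$ like $\Lambda_{\pi-\varepsilon}$, with $c'$ in place of $c_{\pi-\varepsilon}$.

By properties 1 and 2, $\Lambda_\tau$ meets $K$ only in $\partial P$ and is constant near $\partial P$. So an ambient contact isotopy fixing $E$ takes $\Lambda_\varepsilon$ to $\Lambda_{\pi-\varepsilon}$.

The contact isotopy of $\mathbb R^3$ lifts to $\mathbb R^3\times T^*B$ by scaling covectors with its conformal factor. Cut the lift off away from the zero section. It takes $\Lambda_{\pi-\varepsilon}$ to $\Lambda'$ and preserves each slice $\mathbb R^3\times\{b'\}$, $b'\in B$. Near $B$, the set $E$ lies in slices with $b'\notin\operatorname{int}\beta$. Hence the image of $E$ still misses $\overline{\mathcal B}$.

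### Step 3. The loose chart

In $\mathcal B\cap\{x_1<\frac53+\delta\}$, the Legendrian $\Lambda'$ has a two-sheeted front $h_\pm$ over $\{x_1\ge0\}$, coming from the pages $P_{\pi\pm\varepsilon}$. It has these properties:

- $h_\pm=\pm c\,x_1^{3/2}$ near $x_1=0$, with $c>0$;
- $h_+>h_-$ for $0<x_1<\frac53$, by the models near the ends and by $f>0$ in between;
- $h_\pm=\pm\varepsilon(\frac53-x_1)$ near and beyond $x_1=\frac53$;
- $\|h_\pm\|_{C^1}\le C\varepsilon$, with $C$ independent of $\varepsilon$ and $\delta$.

Let $\chi=\chi_1(x_1)\chi_2(x')$. Here $\chi_1$ falls from 1 to 0 between $\frac53+\frac\delta3$ and $\frac53+\frac{2\delta}3$, and $\chi_2$ is supported in $|x'|<\eta$ and equals 1 for $|x'|\le\eta/2$. Consider the fronts
$$(1-t\chi)h_\pm\pm t\chi\,\varepsilon\phi(x_1),\qquad 0\le t\le1 .$$
Each has an ordinary cusp at $x_1=0$. Its sheets otherwise meet only at $x_1=\frac53$, where they cross transversely. So the corresponding Legendrians are embedded. Their $C^1$-norms are $O(\varepsilon)$ uniformly in $\delta$, since the functions are $O(\varepsilon\delta)$ where $\chi_1'\ne0$. For small $\varepsilon$ this is therefore an isotopy supported in $\mathcal B$.

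At $t=1$, divide $\zeta,y_1,y'$ by $\varepsilon$ and then apply $(x',y')\mapsto(4x'/\eta,\ \eta y'/4)$. For small $\varepsilon$ we obtain a chart as in (T1)(1). Pulling it back shows that $\Lambda_\varepsilon$ has a loose chart whose closure misses $E$.

### Step 4. Completing to the unknot

For small $\varepsilon$, the Legendrian $\Lambda_\varepsilon$ is a saucer $h\pm u^{3/2}$ over $P\subset K$, with $h=0$ near $\partial P$. Extend $h$ by zero, and extend $u$ to be negative outside $P$.

Let $E'=\{v\ge0\}$ be a small smooth regular neighbourhood of $E$ in $K$, with boundary transverse to $\partial P$. Let $u'$ be a regularized maximum of $u$ and $\kappa v$, with $\kappa>0$ small. Then $\{u'\ge0\}$ is a smoothing of $P\cup E'$, hence a ball. So $h\pm(u')^{3/2}$ is a standard unknot.

For $E'$ and $\kappa$ small, this unknot differs from $\Lambda_\varepsilon$ only in an arbitrarily small neighbourhood of $E$. It therefore retains the loose chart, and $M$ is overtwisted by (T2).

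Finally, let $\Lambda$ be a closed connected Legendrian disjoint from $N$. The page retracts to a complex of dimension at most $n-1$, and a generic homotopy of that complex misses $\Lambda$. So the page is also trivial in $M\setminus\Lambda$, which is therefore overtwisted. By (T2) and [MNPS, Theorem 1.1], $\Lambda$ is loose. ∎

## 4. A weakly fillable 5-manifold

Write $T^*S^2=\{(x,p)\in\mathbb R^3\times\mathbb R^3:|x|=1,\ x\cdot p=0\}$. Put $\rho=|p|$ and $S^*=\{\rho=1\}$. Let $g_t$ be the Hamiltonian flow of $\rho$ on $\{\rho>0\}$. This is the unit speed geodesic flow, of period $2\pi$. Define
$$\Sigma_1=T^*S^2\times\mathbb R/2\pi\mathbb Z,\quad\alpha_1=d\theta+\lambda,\qquad\qquad \Sigma_2=S^*\times\mathbb C,\quad\alpha_2=\lambda+\tfrac12r^2d\theta .$$
Glue $\{r^2>2\}\subset\Sigma_2$ to $\{\rho>0\}\subset\Sigma_1$ by
$$(v,re^{i\theta})\sim(\rho\,g_\theta v,\ \theta),\qquad \tfrac12r^2=1+\tfrac1\rho. \tag{1}$$
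On the overlap, $\alpha_1=d\theta+\rho(\lambda|_{S^*}+d\theta)=\rho\,\alpha_2$. We obtain a closed contact 5-manifold $\Sigma$. (It is the open book of two negative Dehn twists on $T^*S^2$, but we do not need this.)

The manifold $\Sigma$ is simply connected by van Kampen's theorem: the $\theta$-circle dies in $\Sigma_2$, and $\pi_1(S^*)$ dies in $\Sigma_1$.

**Proposition 1.** *$\Sigma$ has a weak filling with $c_1=0$.*

The idea is Seidel's observation that a squared Dehn twist becomes trivial after a non-exact deformation [Se]. Magnetic terms are also used to build weak fillings in [GNW].

*Proof.* Let $\omega_s=d\lambda+s\sigma$, where $\sigma$ is the pullback of the area form of $S^2$. The $SO(3)$-action has moment map $x\times p\pm sx$, whose norm is $\rho_s=\sqrt{\rho^2+s^2}$. For $s>0$ this function is smooth. Its $\omega_s$-Hamiltonian flow $g^s_t$ rotates each point about the axis of its moment at unit angular speed, so it is $2\pi$-periodic. On $\{\rho>0\}$ we have $g^s\to g$ smoothly as $s\to0$.

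Equip $T^*S^2\times\mathbb C$ with $\Omega_s=\omega_s+r\,dr\wedge d\theta$. Embed $\Sigma_1$ in it by
$$j_s(\xi,\theta)=\Big(g^s_{-\theta}\xi,\ \sqrt{2(1+\rho_s(\xi))}\,e^{i\theta}\Big).$$
Then
$$j_s^*\Omega_s=\omega_s+d\theta\wedge d\rho_s+d\rho_s\wedge d\theta=\omega_s. \tag{2}$$

Choose a smooth function $k$ on $\mathbb C$ with $k=(r^2/2-1)^{-1}$ for $r^2\ge3$ and $k\ge2$ elsewhere. Embed $\Sigma_2$ by
$$j_0(v,w)=\big(k(w)v,\ \sqrt{k(w)}\,w\big).$$
This pulls $\lambda+\frac12r^2d\theta$ back to $k\alpha_2$. On $\{0<\rho\le2\}$ we have $k\alpha_2=\alpha_1$, so $k\alpha_2$ extends to a contact form $\alpha$ on $\Sigma$. By (1), $j_s\to j_0$ smoothly on compact subsets of $\{0<\rho\le2\}$.

Interpolate to obtain maps $J_s$ on $\Sigma$ that equal $j_s$ on $\{\rho\le1\}$, equal $j_0$ outside $\{\rho<2\}$, and converge smoothly to $j_0$ outside $\{\rho<\frac12\}$. Since $j_s$ preserves $\rho$, the map $J_s$ is an embedding for small $s>0$.

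By (2), $J_s^*\Omega_s\to d\alpha$ uniformly on all of $\Sigma$. So for small $s$,
$$\alpha\wedge(J_s^*\Omega_s+\tau\,d\alpha)^2>0\quad\text{for all }\tau\ge0.$$

Since $H_5(T^*S^2\times\mathbb C)=0$, the image of $J_s$ bounds a compact domain $W$. The Liouville ray $\{(tv,0):t>k(0)\}$ leaves the hypersurface and never meets it again. So it points out of $W$, and the boundary orientation is the contact orientation. Finally $c_1(W)=0$, because $\Omega_s$ is a deformation of the canonical form. ∎

## 5. A closed exact Lagrangian

Let $Z=(\mathbb R\times\Sigma,\ \lambda_Z=e^t\alpha)$ be the symplectization.

**Proposition 2.** *$Z$ contains an embedded exact Lagrangian $L\cong S^1\times S^2$.*

As in [Mu2], we fill a loose Legendrian from below and cap it from above. Lemma 3 is inspired by the treatment of negative stabilizations in [CMP].

### 5.1. Spun Legendrians

Let $\ell\subset S^*$ be the circle of unit covectors at the north pole. Euler angles identify a neighbourhood of the torus $\{g_qe:e\in\ell,\ q\in\mathbb R/2\pi\mathbb Z\}$ in $S^*$ with $\mathbb R/2\pi\mathbb Z\times D^*\ell$, so that $\lambda=dq+\lambda_\ell$. The fibre coordinate of $D^*\ell$ is the angular momentum about the polar axis. Hence $\Sigma_2$ contains the open set
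$$\big((\mathbb R/2\pi\mathbb Z\times\mathbb C)\times D^*\ell,\quad dq+\tfrac12r^2d\theta+\lambda_\ell\big). \tag{3}$$
A Legendrian curve $c$ in the first factor gives a Legendrian surface $c\times\ell$, its *spin*. In $\Sigma_1$, the point $(q,re^{i\theta},e)$ is $(\rho\,g_ae,\theta)$, where $a=q+\theta$.

Let $w:\mathbb R\to\mathbb C$ be a proper immersion that is radial near $\pm\infty$, at angles $\theta_\pm\in\mathbb R$. Put
$$\Delta=\theta_+-\theta_-,\qquad A=\int_w\tfrac12r^2d\theta,\qquad\nu=\Delta-A.$$
Take the Legendrian lift of $w$ with $a=0$ near $-\infty$. Then $a=\nu$ near $+\infty$.

Suppose that $\nu\in\pi\mathbb Z$ and the lift is embedded. Each end of the spin is then a punctured neighbourhood of the origin in the cotangent fibre of a pole. Adding the two missing points gives a smooth Legendrian sphere $\Lambda(w)$. Write $S_\theta\subset\Sigma_1$ for the zero section at angle $\theta$. The sphere $\Lambda(w)$ misses $S_\theta$ unless $\theta\equiv\theta_\pm$.

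**Lemma 3.** *Suppose $w$ is embedded, $\theta_-<0<\theta_+$, $\Delta<2\pi$ and $\nu=\pi$. Then $\Lambda(w)$ is loose in $\Sigma\setminus S_0$.*

*Proof.* Reverse $w$, and give it the end angles $\theta_+$ and $\theta_-+2\pi$. This replaces $(\Delta,A)$ by $(2\pi-\Delta,-A)$, so $\nu$ becomes $2\pi-\nu=\pi$. The sphere changes only by $q\mapsto q-\pi$. This is the contactomorphism induced by the antipodal map of $S^2$, and it preserves $S_0$.

So we may instead assume $0<\theta_-<\theta_+<2\pi$. We keep both end angles in $(0,2\pi)$, so all the following isotopies avoid $S_0$. By the Schoenflies theorem and area correction, any two embedded curves with $\nu=\pi$ and $0<\theta_-<\theta_+<2\pi$ are isotopic through such curves. It suffices to treat one model.

Choose a smooth $f(r)$ with $f'<0$ for $r<2$ and $f=0$ for $r\ge2$. Let $w_0$ come from infinity along $\theta=\pi-f(r)$ until $r$ is slightly less than 2. It then follows a simple arc and returns to infinity along $\theta=\pi+f(r)$. Choose the arc so that $w_0$ encloses a region of area $\pi$ in $\{r<2\}$. This region is encircled clockwise, so $A=-\pi$ and $\nu=\pi$.

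For small $\Delta$ of either sign, define $w_\Delta$ using the strands $\theta=\pi\mp(f(r)+\Delta/2)$. Perturb the arc so that $\nu$ stays equal to $\pi$. Where the two strands are close, their $q$-coordinates differ by approximately $\pi$. So all the lifts are embedded, including the one at $\Delta=0$.

For $\Delta>0$ the plane curve is embedded. For $\Delta<0$ it has one transverse double point, bounding a loop of area close to $\pi$.

Fix such a $\Delta<0$. Shrink the loop by a compactly supported isotopy of the plane, keeping its area in $(0,2\pi)$, and maintain $\nu=\pi$ by area correction. The lifts stay embedded and end with a small kink, that is, a stabilization. By (3) and (T1)(2), the spin is loose. ∎

### 5.2. Elementary cobordisms

A *cobordism* will mean an embedded exact Lagrangian with cylindrical ends whose primitive vanishes on all ends. Cobordisms can be concatenated. A Legendrian isotopy gives one: apply to the cylinder the lifted contact isotopy, with its Hamiltonian cut off near $-\infty$.

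We also need the standard handles (compare [DR]). Let $u_t(p)$ be smooth in $t>0$ and $p\in\mathbb R^2$, and nondecreasing in $t$. Assume that it is independent of $t$ outside a compact set, and that 0 is a regular value of $(t,p)\mapsto u_t(p)$.

Identify the symplectization of $J^1\mathbb R^2$ with $T^*(\mathbb R_+\times\mathbb R^2)$. The two-valued function $\Phi=\pm t\,u_t^{3/2}$ generates an immersed Lagrangian there. It is embedded, because $\partial_t(tu_t^{3/2})>0$ where $u_t>0$. Its primitive $t\partial_t\Phi-\Phi$ vanishes wherever $\partial_tu_t=0$.

So we get a cobordism from the initial front $\pm u_t^{3/2}$ to the final one. If $u_t$ varies slowly in $\log t$, the cobordism stays close to the trace of these Legendrians. We call this operation *increasing $u$*.

### 5.3. Proof of Proposition 2

Near either pole, take geodesic normal coordinates $x$ and dual coordinates $p$. Then $\alpha_1=d\zeta-x\,dp$ with $\zeta=\theta+p\cdot x$. We draw fronts over the $p$-plane. A radial front $\zeta(\rho)$ describes a spun Legendrian with
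$$\theta=\zeta-\rho\zeta',\qquad a=\zeta'\ \text{ (north pole)},\qquad a=\pi+\zeta'\ \text{ (south pole)}.$$

**Step 1. A disc.** Let $u(\rho)$ be a small nonincreasing function that is a positive constant near 0 and has one simple zero. Let $U$ be the sphere with front $\pm u^{3/2}$ at the north pole. Increasing $u$ from a negative function gives a disc filling of $U$.

The two sheets of the corresponding plane curve $w$ are graphs over $\rho$, on opposite sides of $\theta=0$. So $U=\Lambda(w)$ with $w$ embedded, $\theta_\pm=\pm u(0)^{3/2}$ and $\nu=0$.

**Step 2. A 2-handle.** Take $\delta\ll\theta_+$ so small that, for $\rho\le\delta$, the two sheets are $\{a=0,\ \theta=\theta_\pm\}$. An embedded arc in $\{(a,\rho):0\le a<2\pi,\ \rho>0\}$ lifts, by $d\theta=-\rho\,da$, to an embedded spun Legendrian.

Put $u_0=\rho^2-\eta^2$ with $\eta\ll\delta$. In the $(a,\rho)$-plane, isotope the part $\rho<\delta$ of the positive sheet to the following embedded arc.

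- It leaves $(0,0)$ vertically and stays in $\{a<\pi,\ \rho<\delta/3\}$ until it descends along $a=\pi-(u_0^{3/2})'$ to the point $(\pi,\eta)$.
- It then rises along $a=\pi+(u_0^{3/2})'$ and continues as a graph over $\rho$, returning to $a=0$ before $\rho=\delta$.

Lift this isotopy, keeping the part $\rho\ge\delta$ fixed. The coordinate $\theta$ changes by $O(\delta)$, so the negative sheet is not met.

Near the south pole, the front is now a constant plus $\pm u_0^{3/2}$. Increase $u_0$ by linear interpolation to a radial function $u_1$. Choose $u_1=\rho^2+\text{const}>0$ near 0, $u_1'>0$ for $\rho>0$, and $u_1=u_0$ for $\rho\ge2\eta$. This attaches a 2-handle and splits the sphere into two spheres:

- $S'$, the spin of an arc from $(0,0)$ to $(\pi,0)$;
- $\Gamma$, whose positive sheet is a graph over $\rho$ ending at $(\pi,0)$.

The link $\Gamma\sqcup S'$ is filled by $S^2\times[0,1]$.

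The projections to $T^*S^2$ of $S'$ and of the positive sheet of $\Gamma$ meet only at the zero covector of the south pole. There the $\theta$-coordinate of $S'$ is smaller, by $2u_1(0)^{3/2}$. So we can translate $S'$ by $-\theta_+$ in $\theta$ without meeting $\Gamma$. The contact dilations $(p,\theta)\mapsto(\kappa p,\kappa\theta)$ then move $S'$ arbitrarily close to $S_0$, still avoiding $\Gamma$.

Straighten the new end of $\Gamma$ by a small isotopy. Then $\Gamma=\Lambda(w)$, where the two sheets of $w$ are again graphs over $\rho$ on opposite sides of $\theta=0$, and now $\nu=\pi$. By Lemma 3, we may assume that $\Gamma$ has a loose chart disjoint from $S'$.

**Step 3. A 1-handle.** Form the Legendrian connected sum of $\Gamma$ and $S'$ along an arc avoiding the loose chart. This attaches a Lagrangian 1-handle [DR], locally of the form in §5.2. Choose its framing so that the filling stays orientable. We obtain a loose sphere $\Lambda$ with an exact filling in $Z$ diffeomorphic to $S^1\times S^2$ minus a ball.

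**Step 4. The cap.** The sphere $\Lambda$ is null-homologous in $\Sigma$. Since $\pi_1\Sigma=0$, it is null-homotopic. Also $\pi_2U(3)=0$. So the $h$-principle gives a proper Lagrangian immersion $\mathbb R^3\to Z$ that is cylindrical over $\Lambda$ at $-\infty$. It is automatically exact.

We can make its number of double points even. The formal Lagrangian data can be changed in a ball by any element of $\pi_3U(3)$. By the Whitney–Smale classification, the parity then changes by the image of that element in $\pi_3V_{6,3}=\mathbb Z/2$. This homomorphism is onto, because $\mathbb C^3$ contains both an embedded totally real 3-sphere [AR] and Whitney's Lagrangian sphere with one double point.

The immersion misses $\{t>T\}$ for large $T$, and this region has infinite Gromov width. So (T4) gives an embedded cap. Translate the filling far down and glue it to the cap. The result is an embedded Lagrangian $S^1\times S^2$. It is exact, because both pieces are exact and $\Lambda$ is connected. ∎

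## 6. From the Lagrangian to a plastikstufe

We immerse an overtwisted disc in standard space, and separate its sheets by displacing $L$.

**Lemma 4.** *There are a neighbourhood $Y$ of $D$ in $(\mathbb R^3,\alpha_{ot})$, a contact immersion $\iota:Y\to\mathbb R^3_{std}$ and a smooth function $\chi:Y\to[0,1]$ with the following property. If $y\ne y'$ lie in $D$ and $\iota(y)=\iota(y')$, then $\{\chi(y),\chi(y')\}=\{0,1\}$.*

*Proof.* For $r_0<\pi$, the cylinder $\{r<r_0\}$ embeds in $\mathbb R^3_{std}$. Indeed, substituting $\theta=\theta'+Cz$ gives
$$\alpha_{ot}=(\cos r+Cr\sin r)\,dz+r\sin r\,d\theta'.$$
For large $C$ the first coefficient is positive on the cylinder. Dividing by it gives $dz+h(r)\,d\theta'$, with $h=r^2+O(r^4)$ and $h'>0$ for $r>0$. This is standard.

Cut $D$ along a diameter into closed half-discs $D_\pm$. Near the boundary semicircle of either half, take the contact Hamiltonian $-\theta$ for a branch of $\theta$, and cut it off. Along $r=\pi$ we have $\alpha_{ot}=-dz$ and $d\alpha_{ot}=-\pi\,dr\wedge d\theta$. So its vector field has $\dot r=-1/\pi$ on the semicircle, and its flow pushes the half-disc into $\{r<\pi\}$. Thus a neighbourhood of each $D_\pm$ embeds in $\mathbb R^3_{std}$.

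The diameter is a Legendrian arc, so it has arbitrarily small neighbourhoods contactomorphic to star-shaped domains in $\mathbb R^3_{std}$. The contact disc theorem [Ge, §2.6], proved by dilation, applies to such domains. After composing one embedding with a contactomorphism of $\mathbb R^3_{std}$, the two therefore agree near the diameter. They glue to an immersion $\iota$.

The pairs of distinct points of $D$ with equal image form a compact set. Each such pair has one point in $D_+\setminus D_-$ and the other in $D_-\setminus D_+$. Take $\chi=1$ on the first points and $\chi=0$ on the second. ∎

Let $\lambda_0=\sum\frac12r_j^2d\theta_j$ be the standard Liouville form on complex space.

**Proposition 5.** *For every $k\ge0$, the contact manifold $(\Sigma\times\mathbb C^{k+2},\ \alpha+\lambda_0)$ contains a plastikstufe with core $T^k\times L$.*

*Proof.* Since $\mathbb R\times T^k$ embeds in $\mathbb R^{k+1}$, the manifold $\mathbb R^3_{std}\times T^*T^k=J^1(\mathbb R\times T^k)$ embeds in standard $(\mathbb R^{2k+3},\alpha_0)$. Scaling covectors by the conformal factor extends $\iota$ to a contact immersion
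$$\iota:Y'=Y\times T^*T^k\to\mathbb R^{2k+3}.$$
The conclusion of Lemma 4 holds on $N_0=D\times T^k$. Put $\beta=\iota^*\alpha_0$, and let $R$ be its Reeb field, with flow $R^t$.

Translation in the symplectization is an exact Lagrangian isotopy of $L$, and it eventually displaces $L$. So there is a compactly supported Hamiltonian $H_t$ on $Z$ whose time-one map displaces $L$. Let $\psi_c$ be the time-one map of $cH_t$. Then $\psi_0=\mathrm{id}$ and $\psi_1(L)\cap L=\emptyset$.

Give $Y'\times Z$ the contact form $\beta+\varepsilon\lambda_Z$. In a Weinstein neighbourhood of $L$ we have $\lambda_Z=\lambda+dF$, since $L$ is exact. The map
$$\Psi^1_\varepsilon(y,b)=(R^{-\varepsilon F(b)}y,\ b)$$
is defined near $N_0\times L$ for small $\varepsilon$, and pulls $\beta+\varepsilon\lambda_Z$ back to $\beta+\varepsilon\lambda$. After a rescaling of the covectors of $L$, this is the model of a plastikstufe with core $T^k\times L$.

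Let $\Psi^2_\varepsilon$ be the time-one map of the contact Hamiltonian $\varepsilon\chi(y)H_t(b)$. The $Y'$-component of its vector field is $O(\varepsilon)$. The $Z$-component $X$ satisfies
$$i_Xd\lambda_Z=-\chi\,dH_t+\varepsilon H_t\,d\chi(R)\,\lambda_Z .$$
Therefore the contact immersions
$$(\iota\times\mathrm{id})\circ\Psi^2_\varepsilon\circ\Psi^1_\varepsilon\quad\text{into}\quad(\mathbb R^{2k+3}\times Z,\ \alpha_0+\varepsilon\lambda_Z)$$
converge smoothly near $N_0\times L$, as $\varepsilon\to0$, to
$$(y,b)\longmapsto\big(\iota(y),\ \psi_{\chi(y)}(b)\big).$$
This limit is a local diffeomorphism. By Lemma 4, it is injective on the compact set $N_0\times L$. So for small $\varepsilon$ we obtain an embedded plastikstufe.

Finally, divide the contact form by $\varepsilon e^t$ to get $\alpha+\varepsilon^{-1}e^{-t}\alpha_0$. The second term is the Liouville form of the symplectization of $\mathbb R^{2k+3}_{std}\subset S^{2k+3}$. That symplectization is an open subset of $(\mathbb C^{k+2},\lambda_0)$. ∎

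## 7. Closing up

The next lemma uses the branched covering construction of [NP]. Weak fillings of such covers are studied in [Gi].

**Lemma 6.** *Let $(W,\omega)$ be a weak filling of $(V^{2m+1},\alpha)$, and let $R>0$. There are a closed surface $F$ of positive genus and a contact form $\beta$ on $V\times F$ such that:*

- *$V\times F$ is weakly filled by $W\times F$ with a product symplectic form;*
- *$(V\times D^2_R,\ \alpha+\lambda_0)$ embeds in $(V\times F,\beta)$, preserving the forms.*

*Proof.* Take the form on $V\times T^2$ given by (T5), and orient $T^2$ so that it is positive. Near two points of $T^2$, trivialize by radial parallel transport of the contact connection. After a fibrewise contactomorphism and a rescaling, the form there is $\alpha+H\,d\theta$, with $H/r^2$ smooth and positive. For $r>0$ the contact condition reads $\partial_rH>0$.

Replace $H$ by $\chi H+(1-\chi)cr^2$, where $\chi(r)$ increases from 0 to 1 and $c>0$ satisfies $cr^2\le H$. This preserves the contact condition, so we may assume $H=cr^2$ near $r=0$.

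Let $F\to T^2$ be a cyclic cover of degree $j$, totally branched over the two points, with local model $(r,\theta)\mapsto(r,j\theta)$. Near the branch points, the pulled-back form is $\beta=\alpha+jH(v,r,j\theta)\,d\theta$. It is smooth and contact. In the new radial coordinate $\sqrt{2jH}$ it equals $\alpha+\lambda_0$. For large $j$ this chart contains $V\times D_R^2$.

Let $\omega_F$ be an area form on $F$. Then
$$\beta\wedge(\omega+K\omega_F+\tau\,d\beta)^{m+1}=\beta\wedge(\omega+\tau\,d\beta)^{m+1}+(m+1)K\,\beta\wedge(\omega+\tau\,d\beta)^m\wedge\omega_F .$$
The second term involves only the restrictions to the fibres $V\times\{pt\}$, where $\beta$ defines $\ker\alpha$. So it is positive for all $\tau\ge0$. By compactness, the first term is positive for $\tau\ge\tau_0$, for some $\tau_0$. For large $K$ the second term dominates on $[0,\tau_0]$. Hence $\omega+K\omega_F$ gives a weak filling. ∎

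**Proof of Theorem B.** (a) Put $k=n-4$. The plastikstufe of Proposition 5 has core $S^2\times T^{n-3}$, and it lies in $\Sigma\times(D^2_R)^{n-2}$ for some $R$. Start from Proposition 1 and apply Lemma 6 a total of $n-2$ times. This embeds the plastikstufe in a closed contact manifold
$$M^{2n+1}=\Sigma\times F_1\times\dots\times F_{n-2},$$
weakly filled by $W\times F_1\times\dots\times F_{n-2}$. The first Chern class of the filling vanishes on $\pi_2$, because $c_1(W)=0$ and the surfaces are aspherical. So $M$ is tight, by (T2) and (T3).

(b) By (a), $M^9$ contains $\mathcal U\times D^*_\epsilon S^1$ with the product form, for some $\epsilon>0$ and some neighbourhood $\mathcal U$ of $D\times S^2$ in $\mathbb R^3\times T^*S^2$.

Suppose $\mathcal U$ is overtwisted. By (T2), it contains a plastikstufe $N$ inside a ball $O$. Then $N\times S^1$ is a plastikstufe in $M^9$, contained in $O\times D^*_\epsilon S^1$. This set has $H^2=0$, so the symplectic form of the filling is exact on $N\times S^1$. That contradicts (T3). Hence $\mathcal U$ is tight.

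In both cases the standard unknot is not loose, by (T2). ∎

## References

- [Ad] J. Adachi, *Plastikstufe with toric core*, arXiv:1609.00837.
- [AR] P. Ahern, W. Rudin, *Totally real embeddings of $S^3$ in $\mathbb C^3$*, Proc. Amer. Math. Soc. 94 (1985).
- [BEM] M. S. Borman, Y. Eliashberg, E. Murphy, *Existence and classification of overtwisted contact structures in all dimensions*, Acta Math. 215 (2015).
- [Bo] F. Bourgeois, *Odd dimensional tori are contact manifolds*, Int. Math. Res. Not. (2002).
- [CMP] R. Casals, E. Murphy, F. Presas, *Geometric criteria for overtwistedness*, J. Amer. Math. Soc. 32 (2019).
- [CN] R. Chiang, K. Niederkrüger-Eid, *An overtwisted convex hypersurface in higher dimensions*, Algebr. Geom. Topol. 25 (2025).
- [DR] G. Dimitroglou Rizell, *Legendrian ambient surgery and Legendrian contact homology*, J. Symplectic Geom. 14 (2016).
- [EM] Y. Eliashberg, E. Murphy, *Lagrangian caps*, Geom. Funct. Anal. 23 (2013); arXiv:1303.0586.
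- [EMi] Y. Eliashberg, N. Mishachev, *Introduction to the h-principle*, AMS, 2002.
- [Ge] H. Geiges, *An introduction to contact topology*, Cambridge University Press, 2008.
- [Gi] F. Gironella, *On some examples and constructions of contact manifolds*, Math. Ann. 376 (2020).
- [GNW] P. Ghiggini, K. Niederkrüger, C. Wendl, *Subcritical contact surgeries and the topology of symplectic fillings*, arXiv:1408.1051.
- [Hu] Y. Huang, *On plastikstufe, bordered Legendrian open book and overtwisted contact structures*, J. Topol. 10 (2017); arXiv:1607.08262.
- [MNPS] E. Murphy, K. Niederkrüger, O. Plamenevskaya, A. Stipsicz, *Loose Legendrians and the plastikstufe*, Geom. Topol. 17 (2013); arXiv:1211.3895.
- [MNW] P. Massot, K. Niederkrüger, C. Wendl, *Weak and strong fillability of higher dimensional contact manifolds*, Invent. Math. 192 (2013).
- [Mu1] E. Murphy, *Loose Legendrian embeddings in high dimensional contact manifolds*, arXiv:1201.2245.
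- [Mu2] E. Murphy, *Closed exact Lagrangians in the symplectization of contact overtwisted disks*, preprint, 2013.
- [Ni1] K. Niederkrüger, *The plastikstufe – a generalization of the overtwisted disk to higher dimensions*, Algebr. Geom. Topol. 6 (2006).
- [Ni2] K. Niederkrüger, *On fillability of contact manifolds*, Habilitation, Toulouse, 2013.
- [NP] K. Niederkrüger, F. Presas, *Some remarks on the size of tubular neighborhoods in contact topology and fillability*, Geom. Topol. 14 (2010).
- [Se] P. Seidel, *Lectures on four-dimensional Dehn twists*, Lecture Notes in Math. 1938, Springer, 2008.
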